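# The weight–monodromy conjecture for non-abelian complete intersections, cyclic covers and nearby cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Deligne's weight–monodromy conjecture over $p$-adic fields, in both its $\ell$-adic and $p$-adic forms, for smooth proper zero loci of equivariant vector bundles in GIT quotients of smooth affine varieties by reductive groups. This extends the theorems of Scholze and of Binda–Kato–Vezzani from toric varieties to Grassmannians and other non-abelian quotients. We also prove that the conjecture passes from an arbitrary smooth projective variety to its cyclic covers branched along smooth ample divisors. We prove the local weight–monodromy conjecture of Hansen–Zavyalov in full, and deduce that the global conjecture holds up to an error of one for the vanishing cohomology of every smooth ample divisor.

## 1. Introduction

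Let $K$ be a finite extension of $\mathbb Q_p$ with residue field $k$. For $\ell\ne p$, write $H^i(X)=H^i_{\text{ét}}(X_{\bar K},\mathbb Q_\ell)$. For $\ell=p$ and $X$ smooth and proper, $H^i(X)$ denotes Hyodo–Kato cohomology, that is, $D_{\rm pst}$ of $p$-adic étale cohomology.

These spaces carry a filtration $W_\bullet$ by Frobenius weights and a nilpotent operator $N$ with monodromy filtration $M_\bullet$. Such a space is *monodromy-pure of weight $w$* if $M_j=W_{w+j}$ for all $j$. This property passes to direct summands and is insensitive to finite extensions of $K$, which we make freely.

**Weight–monodromy conjecture.** *If $X$ is smooth and proper over $K$, then $H^i(X)$ is monodromy-pure of weight $i$.*

### Previous results

The equal characteristic analogue is due to Deligne [De], completed by Terasoma and T. Ito. In mixed characteristic, the classical cases are good reduction, abelian varieties, and degrees $i\le2$ (Rapoport–Zink [RZ], with de Jong's alterations). Apart from results on special threefolds and on Shimura varieties, the main further cases are these.

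- T. Ito [It] treated varieties uniformized by Drinfeld's upper half spaces, by proving a case of the Hodge standard conjecture. See [Mi] for extensions by Dat and Mieda.
- Scholze [Sch] treated set-theoretic complete intersections in smooth projective toric varieties, for $\ell\ne p$. Binda–Kato–Vezzani [BKV] treated scheme-theoretic ones for $\ell=p$.
- Wear [We] treated complete intersections in abelian varieties, for $\ell\neq p$.
- K. Ito and Zou [IZ] treated hyper-Kähler varieties.

There is also a local conjecture, asserting that nearby cycles are monodromy-pure [HZ, Conjecture 4.1.1]. In equal characteristic it is a theorem of Gabber. Hansen and Zavyalov proved it in mixed characteristic for models whose generic fibre admits, étale locally on the model, an étale map to a polydisc.

### New results

Smooth algebraic varieties below are quasi-projective and equidimensional, but possibly disconnected.

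Let a connected reductive group $G$ act on an affine variety $A$, and let $\theta$ be a character of $G$. A geometric point $a$ is *$\theta$-stable* if its stabilizer is finite and the orbit of $(a,1)$ in $A\times\mathbb A^1$ is closed, where $G$ acts on $\mathbb A^1$ by $\theta^{-1}$. The stable locus is open and has a quasi-projective geometric quotient [Ki].

**Definition 1.1.** Suppose $A$ is smooth. Let $s$ be an invariant section of a $G$-equivariant vector bundle $E$ of constant rank on $A$. Let $\tilde X$ be a nonempty invariant open subscheme of the zero scheme of $s$ such that:

1. $s$ is transverse to the zero section along $\tilde X$;
2. the geometric points of $\tilde X$ are $\theta$-stable with trivial stabilizer.

We call the smooth variety $X=\tilde X/G$ a *GIT complete intersection*.

No positivity is required of $E$, and nothing is assumed about reduction modulo $p$. Taking $G=1$ and $E=0$ shows that **every smooth affine variety is a GIT complete intersection**.

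**Theorem A.** *Every proper GIT complete intersection over $K$ satisfies the weight–monodromy conjecture, for all $\ell$ including $\ell=p$. In particular, the conjecture holds for:*

1. *smooth zero schemes, of the expected dimension, of sections of completely reducible homogeneous vector bundles on products of Grassmannians;*
2. *smooth scheme-theoretic complete intersections in partial flag varieties of $\mathrm{GL}_n$ or $\mathrm{Sp}_{2n}$.*

To my knowledge this is new already for hypersurfaces in Grassmannians. Case (1) also contains the smooth Fano schemes, of the expected dimension, of linear subspaces on complete intersections.

The next three theorems put no restriction on the ambient variety.

**Theorem B.** *Let $X$ be any smooth projective variety over $K$. Let $X'\to X$ be a cyclic cover, totally ramified along a smooth ample divisor and étale elsewhere. Then $H^i(X')/H^i(X)$ is monodromy-pure of weight $i$, for all $i$ and all $\ell$ including $p$. Hence the conjecture holds for $X'$ if and only if it holds for $X$.*

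For example, the conjecture holds for all iterated covers of this kind of Ito's varieties, and of varieties with good reduction, however badly the branch divisors reduce.

**Theorem C (the local weight–monodromy conjecture).** *Let $\ell\ne p$. Let $\mathcal X$ be a flat $\mathcal O_K$-scheme of finite type, or an admissible formal $\mathcal O_K$-scheme, with smooth generic fibre of dimension $d$. Then the perverse sheaf $\mathrm{gr}^M_j(R\Psi_{\mathcal X}\mathbb Q_\ell[d])$ is pure of weight $d+j$ for every $j$.*

**Theorem D.** *Let $\ell\neq p$, and let $Y$ be a smooth ample divisor of dimension $n$ in any smooth projective variety $X$ over $K$. On $H^n_{\rm van}(Y)=H^n(Y)/H^n(X)$ we have*
$$M_{j-1}\subset W_{n+j}\subset M_{j+1}\qquad\text{for all }j.$$

The global conjecture for arbitrary smooth proper varieties is not proved here.

### Method

We allow non-proper varieties and keep track of their intersection forms. Up to a Tate twist and a nonzero scalar, the intersection form of $\tilde X/G$ embeds in that of $\tilde X/T$, where $T$ is a maximal torus. The latter variety is an open part of a toric intersection, which may be very singular elsewhere. A small $p$-adic perturbation makes the equations generic without changing the motive of a large quasi-compact part. In this way everything is reduced to smooth toric hypersurfaces, where the conjecture is known.

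Passing from $G$ to $T$ is the abelianization idea of Ellingsrud–Strømme [ES] and Martin [Ma]. Deforming to hypersurfaces to prove purity was used by Scholl [Sl] for the Weil conjectures. The local constancy of rigid motives used in §4 is a form of results in [AGV] and [BKV].

## 2. Motives and intersection forms

All motives and Chow groups have rational coefficients. Write $h(U)$ for the covariant motive of $U$, and $\langle m\rangle$ for the twist $(m)[2m]$. We use four known facts.

**(F1) Algebraic motives** [Vo, Dé]. For smooth $U$, we have $\operatorname{Hom}(h(U),\mathbf 1\langle r\rangle)=CH^r(U)$. A projective morphism $\pi:F\to U$ of smooth varieties, with $m=\dim F-\dim U$, has a Gysin morphism $\pi^!:h(U)\langle m\rangle\to h(F)$. It induces $\pi_*$ on Chow groups and is compatible with products. A smooth divisor $D\subset U$ gives a Gysin triangle
$$h(U\setminus D)\to h(U)\to h(D)\langle1\rangle\to,$$
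natural for automorphisms of the pair.

**(F2) Rigid motives** [Ay], [BV, §1]. There is a monoidal analytification functor to the category $\mathrm{RigDA}(K)$, sending $h(U)$ to $h(U^{\rm an})$. Motives of smooth rigid spaces satisfy descent for open coverings and are invariant under products with closed polydiscs. Motives of smooth quasi-compact separated spaces are compact objects.

From now on, motives are taken in $\mathrm{RigDA}(K)$, and we write $h(U)$ for $h(U^{\rm an})$.

**(F3) Realizations** [BV, §3], [BKV, §3], [BGV, §4]. Both $\ell$-adic and Hyodo–Kato cohomology come from monoidal realizations of compact rigid motives, compatible with their algebraic counterparts. We write $H^i(\mathsf P)$ for the cohomology of a compact motive $\mathsf P$. Thus $H^i(\mathsf P\langle m\rangle)=H^{i-2m}(\mathsf P)(-m)$.

**(F4) Toric hypersurfaces** [Sch, Theorem 9.6], [BKV, Theorem 5.6]. A smooth geometrically connected hypersurface in a smooth projective toric variety satisfies the weight–monodromy conjecture for every $\ell$.

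**Lemma 2.1.** *Let $U$ be a smooth variety. Then $h(U)$ is compact and dualizable. If the adic space $U^{\rm an}$ is an increasing union of quasi-compact opens $\Omega(R)$, then $h(\Omega(R))\to h(U)$ has a section for large $R$.*

*Proof.* By resolution of singularities and Gysin triangles, $h(U)$ lies in the thick subcategory generated by twists of motives of smooth projective varieties. These are compact and dualizable. By descent, $h(U)=\operatorname{colim}_R h(\Omega(R))$. Compactness makes the identity factor through some $h(\Omega(R))$. ∎

If $U$ is smooth of dimension $d$, the diagonal class in $CH^d(U\times U)$ defines the *intersection form*
$$\delta_U:h(U)\otimes h(U)\to\mathbf 1\langle d\rangle .$$
If $U$ is projective, this form is perfect by Poincaré duality. In general, the $\ell$-adic realization of the adjoint morphism
$$\delta_U^\sharp:h(U)\to h(U)^\vee\langle d\rangle$$
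is the natural map $H^*_c(U)\to H^*(U)$. Indeed, $\delta_U$ is the restriction of the intersection form of any smooth compactification.

**Definition 2.2.** Write $U\prec U'$ if $\dim U'=\dim U+2m$ for some $m\ge0$ and there is a morphism $\varphi:h(U)\langle m\rangle\to h(U')$ such that
$$\delta_{U'}\circ(\varphi\otimes\varphi)=\lambda\,\delta_U\langle 2m\rangle\qquad\text{for some }\lambda\in\mathbb Q^\times .$$
We call $\lambda$ the *multiplier*.

This relation is transitive. An open immersion $U\subset U'$ gives $U\prec U'$ with multiplier $1$. Relations having the same dimensions and multiplier can be added over finite disjoint unions.

Our main geometric result is the following.

**Theorem 2.3.** *Let $U$ be a GIT complete intersection, not necessarily proper. After a finite extension of $K$, we have $U\prec\Sigma$, where $\Sigma$ is a finite disjoint union of smooth geometrically connected hypersurfaces in smooth projective toric varieties.*

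We prove it in §§3–5. All applications pass through the next corollary.

**Corollary 2.4.** *Let $U$ be a GIT complete intersection.*

1. *Let $\mathsf P$ be a direct summand of $h(U)$ on which $\delta_U$ is perfect. Then $H^i(\mathsf P)$ is monodromy-pure of weight $i$, for all $i$ and $\ell$.*
2. *For $\ell\ne p$, after a finite extension of $K$, the map $H^i_c(U)\to H^i(U)$ factors through a monodromy-pure Galois representation of weight $i$.*

*Proof.* Take $\varphi$ from Theorem 2.3 and put $\mathsf Q=h(\Sigma)\langle-m\rangle$. By (F4), the space $H^i(\mathsf Q)=H^{i+2m}(\Sigma)(m)$ is monodromy-pure of weight $i$. Suppressing twists, Definition 2.2 says
$$\lambda\,\delta_U^\sharp=\varphi^\vee\circ\delta_\Sigma^\sharp\circ\varphi .$$
So $\delta_U^\sharp$ factors through $\mathsf Q$, which proves (2). In (1), the isomorphism $\mathsf P\to\mathsf P^\vee\langle\dim U\rangle$ factors through $\mathsf Q$. Hence $\mathsf P$ is a direct summand of $\mathsf Q$. ∎

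## 3. Three algebraic constructions

**Lemma 3.1.** *Let $U,F,U'$ be smooth of dimensions $d,\ d+m,\ d+2m$. Let $\pi:F\to U$ be projective, and let $a:h(F)\to h(U')$ be a morphism. Suppose there is $e\in CH^m(F)$ with*
$$\delta_{U'}\circ(a\otimes a)=(\Delta_F)_*e,\qquad \pi_*e=\lambda[U],\quad\lambda\ne0 .$$
*Then $U\prec U'$ with multiplier $\lambda$.*

*Proof.* Put $\varphi=a\circ\pi^!$. By (F1), the morphism $\delta_{U'}\circ(\varphi\otimes\varphi)$ is given by the class
$$(\pi\times\pi)_*(\Delta_F)_*e=(\Delta_U)_*\pi_*e=\lambda[\Delta_U].\qquad∎$$

Taking $F=U'$, $a=\mathrm{id}$ and $e=1$ gives the first construction.

**Lemma 3.2.** *If $U'\to U$ is a projective birational morphism of smooth varieties, then $U\prec U'$ with multiplier $1$.* ∎

**Lemma 3.3 (abelianization).** *Let $G$ be split connected reductive, with split maximal torus $T$. Let $\tilde X\to X$ be a $G$-torsor over a smooth variety. Then $X\prec\tilde X/T$.*

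*Proof.* Choose a Borel subgroup $B\supset T$, put $m=\dim G/B$, and consider
$$X_T=\tilde X/T\xrightarrow{\ q\ }F=\tilde X/B\xrightarrow{\ \pi\ }X .$$
The morphism $\pi$ is smooth and projective of relative dimension $m$. Since $B$-torsors are Zariski locally trivial, $q$ is a Zariski locally trivial bundle with fibre $B/T\cong\mathbb A^m$. So $q$ induces isomorphisms on motives and on Chow groups. Put $a=h(q)^{-1}$.

The variety $X_T\times_FX_T$ is likewise an affine space bundle over $F$. The class of the diagonal in $CH^m(X_T\times_FX_T)$ is therefore the pullback of a unique $e\in CH^m(F)$. Since $X_T\times_FX_T=(q\times q)^{-1}(\Delta_F)$, flat base change gives
$$[\Delta_{X_T}]=(q\times q)^*(\Delta_F)_*e .$$
This is the first hypothesis of Lemma 3.1.

The self-intersection formula gives $q^*e=c_m(T_q)$, where $T_q$ is the relative tangent bundle. This bundle is the sum of the line bundles attached to the roots of $B$. The bundle $T_\pi$ is filtered by the line bundles attached to the opposite roots. Hence $e=(-1)^mc_m(T_\pi)$, and
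$$\pi_*e=(-1)^m\chi(G/B)\,[X].$$
The Euler characteristic $\chi(G/B)$ is the order of the Weyl group, so it is nonzero. ∎

**Lemma 3.4 (the Cayley trick).** *Let $P$ be a smooth projective toric variety. Let $Z\subset P$ be cut out transversally by sections $f_1,\dots,f_c$ of line bundles $L_1,\dots,L_c$, with $c\geq2$. Then $Z\prec\Sigma$ with multiplier $(-1)^{c-1}$, where $\Sigma$ is a smooth geometrically connected hypersurface of dimension $\dim Z+2(c-1)$ in a smooth projective toric variety.*

*Proof.* The bundle $P'=\mathbb P(\bigoplus L_i)$ of rank one quotients is smooth, projective and toric. Define $\Sigma\subset P'$ by $\sum y_if_i=0$, where the $y_i$ are the fibre coordinates.

Over $P\setminus Z$, this is a bundle of hyperplanes. Over $Z$, it is smooth because the $df_i$ are independent. The fibres of $\Sigma\to P$ are nonempty projective spaces, so $\Sigma$ is geometrically connected.

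Let $F=P'|_Z$, with inclusion $\iota:F\to\Sigma$. Its normal bundle is $\mathcal N=\ker(\bigoplus L_i\to\mathcal O(1))$. The excess intersection formula gives
$$(\iota\times\iota)^*[\Delta_\Sigma]=(\Delta_F)_*c_{c-1}(\mathcal N).$$
On each fibre $\mathbb P^{c-1}$ of $F\to Z$, the bundle $\mathcal N$ is $\Omega^1(1)$, whose top Chern class has degree $(-1)^{c-1}$. Apply Lemma 3.1 with $a=h(\iota)$. ∎

## 4. Small $p$-adic deformations

The next proposition is the analytic step. The family is not assumed proper, and its Betti numbers may jump.

**Proposition 4.1.** *Let $\mathcal U\to\mathbb A^r$ be a smooth quasi-projective morphism of relative dimension $d$, and let $b_0\in K^r$. Then $U_{b_0}\prec U_b$ for all $b\in K^r$ sufficiently close to $b_0$.*

*Proof.* We may assume $b_0=0$. Let $t$ denote the coordinates on $\mathbb A^r$.

*Step 1: passing to a quasi-compact part.* Cover $\mathcal U$ by finitely many affine opens $\mathcal U_i$, each admitting an étale $\mathbb A^r$-morphism to $\mathbb A^d\times\mathbb A^r$. Choose finitely many generators of each $\mathcal O(\mathcal U_i)$.

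For $R\in|K^\times|$, let $\Omega_i(R)\subset\mathcal U_i^{\rm an}$ be the affinoid where $|t|\leq1$ and these generators have absolute value at most $R$. Put $\Omega(R)=\bigcup_i\Omega_i(R)$. The fibres $\Omega(R)_0$ exhaust $U_0^{\rm an}$. By Lemma 2.1, we may fix $\Omega=\Omega(R)$ and a section
$$\sigma:h(U_0)\to h(\Omega_0)$$
of the natural morphism.

*Step 2: local triviality.* Let $\mathcal W$ be an intersection of some of the $\Omega_i(R)$. It is affinoid, because $\mathcal U$ is separated. Let $D=\{|t|\le\epsilon\}$, with $\epsilon\in|K^\times|$. We claim that $\mathcal W_D\cong\mathcal W_0\times D$ over $D$ when $\epsilon$ is small.

After scaling the coordinates $u$ on $\mathbb A^d$, the affinoid $\mathcal W$ is étale over the unit polydisc in $(u,t)$. By [Hu, Proposition 1.7.1], it has a presentation
$$\mathcal O(\mathcal W)=K\langle u,t,x_1,\dots,x_n\rangle/(g_1,\dots,g_n)$$
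in which $\det(\partial g/\partial x)$ is a unit.

In $\mathcal O(\mathcal W_0\times D)$, with the spectral norm, we have $\|g(u,t,x)\|=O(\epsilon)$. For small $\epsilon$ the Jacobian matrix is invertible there, with inverse bounded independently of $\epsilon$. Newton's method gives a tuple $x'$ with
$$g(u,t,x')=0,\qquad\|x'-x\|=O(\epsilon).$$
It is the only solution within a fixed distance of $x$, this distance being independent of $\epsilon$. It defines a $D$-morphism $\mathcal W_0\times D\to\mathcal W_D$.

In the same way, solving $g(u,0,x'')=0$ near $x$ in $\mathcal O(\mathcal W_D)$ gives a morphism in the other direction. Uniqueness of nearby solutions shows that the two morphisms are inverse. This proves the claim.

Choose one $D$ that works for all the finitely many $\mathcal W$. For $b\in D(K)$, consider the inclusions of fibres
$$i_b:\Omega_b\to\Omega_D,\qquad j_b:\Omega_b\times\Omega_b\to\Omega_D\times_D\Omega_D .$$
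Both induce isomorphisms on motives. Indeed, by descent it suffices to check this on the pieces $\mathcal W_D$ and $\mathcal W_D\times_D\mathcal W'_D$. These are products with $D$, so homotopy invariance applies. No compatibility between the trivializations is needed.

*Step 3: comparing the forms.* Put
$$\tau=h(i_b)^{-1}h(i_0):h(\Omega_0)\to h(\Omega_b).$$
Let $\nu:\Omega_D\times_D\Omega_D\to\Omega_D\times\Omega_D$ be the inclusion. Then $h(\nu)h(j_b)=h(i_b)\otimes h(i_b)$ for every $b\in D(K)$. It follows that $h(\nu)$ is an isomorphism, and therefore
$$h(j_b)\circ(\tau\otimes\tau)=h(j_0).\tag{4.1}$$

The relative diagonal has a class in $CH^d(\mathcal U\times_{\mathbb A^r}\mathcal U)$. By smoothness, this class restricts to $[\Delta_{U_b}]$ on every fibre. Its analytification therefore gives a morphism
$$\delta:h(\Omega_D\times_D\Omega_D)\to\mathbf 1\langle d\rangle$$
such that $\delta\circ h(j_b)$ is the restriction of $\delta_{U_b}$ to $h(\Omega_b)^{\otimes2}$. By (4.1), $\tau$ preserves these restricted forms. Since $\sigma$ is a section, the composite
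$$h(U_0)\xrightarrow{\sigma}h(\Omega_0)\xrightarrow{\tau}h(\Omega_b)\to h(U_b)$$
pulls $\delta_{U_b}$ back to $\delta_{U_0}$. ∎

## 5. Proof of Theorem 2.3

Let $U=\tilde X/G$, with data $(A,\theta,E,s)$ as in Definition 1.1.

### Step 1: reduction to representations

We show that $A$ may be taken to be a representation $V$, and $s$ an equivariant polynomial map from $V$ to another representation.

Let $A'\to A$ be the bundle of frames of $T_A$ and of $E$. It is smooth and affine, with an action of
$$G'=G\times\mathrm{GL}_{\dim A}\times\mathrm{GL}_{\operatorname{rk}E}.$$
Let $\tilde X'$ be the inverse image of $\tilde X$, so that $\tilde X'/G'=U$. Its points have trivial stabilizers. They are $\theta$-stable, because $G'$-orbits in $A'\times\mathbb A^1$ are inverse images of $G$-orbits in $A\times\mathbb A^1$. The section $s$ becomes an equivariant map $A'\to K^{\operatorname{rk}E}$.

Exact sequences of equivariant vector bundles on $A'$ split, because $A'$ is affine and $G'$ is linearly reductive. The pullback of $T_A$ and the bundle $T_{A'/A}$ are both associated with representations of $G'$. Hence
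$$T_{A'}\cong V_1\otimes\mathcal O_{A'}$$
for some representation $V_1$.

Choose an equivariant closed embedding of $A'$ in a representation $V_0$, with normal bundle $\mathcal N_0$. Embed $A'$ in $V=V_0\oplus V_1$ through the first summand. The new normal bundle is
$$\mathcal N_0\oplus(V_1\otimes\mathcal O_{A'})\cong\mathcal N_0\oplus T_{A'}\cong V_0\otimes\mathcal O_{A'} .$$

Let $I$ be the ideal of $A'$ in $V$. By linear reductivity, the resulting equivariant map $V_0^\vee\to I/I^2$ lifts to $I$. This gives an equivariant polynomial map $s_0:V\to V_0$ which vanishes on $A'$ and whose differential is an isomorphism on the normal bundle. Thus $s_0$ is smooth along $A'$, and $A'$ is open in $s_0^{-1}(0)$.

Extend $A'\to K^{\operatorname{rk}E}$ equivariantly to a map $s_1$ on $V$, again by linear reductivity. Then $\tilde X'$ is open in the zero scheme of $(s_0,s_1)$, and this map is smooth along $\tilde X'$. Stability is unaffected by the closed embedding. We rename the new data $(G,V,\theta,s,\tilde X)$.

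### Step 2: reduction to a toric ambient space

Extend $K$ so that $G$ is split, and let $T$ be a split maximal torus. By Lemma 3.3,
$$U\prec\tilde X/T .$$

Choose $T$-weight coordinates on $V$. Let $V^\circ$ be the open set of points that are $\theta$-stable for $T$ and have trivial stabilizer in $T$. It contains $\tilde X$: for $v\in\tilde X$, the $G$-orbit of $(v,1)$ is closed and isomorphic to $G$, so its $T$-orbit is closed.

The set $V^\circ$ is invariant under the full diagonal torus of $V$. Hence $P=V^\circ/T$ is a smooth quasi-projective toric variety. Fix an equivariant projective compactification $\bar P$.

The components of $s$ in a weight basis are semi-invariant polynomials $f_1,\dots,f_c$. They define sections of line bundles on $P$. Let $\mathcal A_i$ be the set of monomials occurring in $f_i$.

Varying all the coefficients of these monomials gives a family of zero schemes $Z_b\subset P$, with $b\in\mathbb A^r$. Let $U_b\subset Z_b$ be the open set where the $c$ differentials are independent. By the Jacobian criterion, the $U_b$ are the fibres of a smooth morphism of relative dimension $n=\dim P-c$.

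If $b_0$ is the original coefficient vector, then $\tilde X/T$ is open in $U_{b_0}$. Proposition 4.1 gives
$$U\prec U_b\qquad\text{for all }b\in K^r\text{ near }b_0 .$$
Such $b$ are Zariski dense. So it suffices to prove the conclusion of the theorem for $U_b$ with $b$ general.

### Step 3: the general member

The linear systems may have base loci, so we work on each torus orbit $O\subset P$ separately. On $O$, each monomial vanishes either identically or nowhere. Let $I_O$ be the set of $i$ for which some monomial in $\mathcal A_i$ is nonzero on $O$. For $i\in I_O$, the nonzero monomials define an equivariant map $\mu_i:O\to\mathbb P^{n_i}$.

Take an equivariant resolution of the closure of $O$ in $\bar P\times\prod_{i\in I_O}\mathbb P^{n_i}$. This is a smooth projective toric compactification $P_O$ of $O$, independent of $b$. The maps $\mu_i$ and the inclusion $O\to\bar P$ extend to it.

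Let $Z_{O,b}\subset P_O$ be the intersection of the pullbacks, under the $\mu_i$, of the hyperplanes with coefficients $b$. Then
$$Z_{O,b}\cap O=Z_b\cap O .$$
By Bertini's theorem in characteristic zero, for general $b$ all the finitely many $Z_{O,b}$ are transverse intersections. Fix such a $b$ near $b_0$.

Let $C$ be a connected component of $U_b$, and let $O$ be the orbit containing its generic point. Then $C\cap O$ is a nonempty open subset of $Z_{O,b}$. Hence $Z_{O,b}$ has dimension $n$, and the closure $C''$ of $C\cap O$ in $Z_{O,b}$ is a connected component.

The morphism $P_O\to\bar P$ maps $C''$ birationally onto the closure of $C$, in which $C$ is open. Let $C'\subset C''$ be the inverse image of $C$. Then $C'\to C$ is projective and birational, and $C'$ is open in $Z_{O,b}$. Lemma 3.2 gives
$$C\prec C'\prec Z_{O,b}$$
with multiplier $1$.

We may replace $Z_{O,b}\subset P_O$ by $Z_{O,b}\times\{0\}\subset P_O\times\mathbb P^1$. Repeating this, we arrange that all these intersections have the same number of equations, at least two. Lemma 3.4 then gives relations $C\prec\Sigma_C$ with a common dimension and multiplier. Their sum is $U_b\prec\coprod_C\Sigma_C$. This proves Theorem 2.3. ∎

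## 6. Proofs of Theorems A and B

*Proof of Theorem A.* If $X$ is a proper GIT complete intersection, it is projective, so $\delta_X$ is perfect. Apply Corollary 2.4(1) with $\mathsf P=h(X)$. It remains to check that the listed varieties are GIT complete intersections.

(1) For $\mathrm{Gr}(r,n)$, let $G=\mathrm{GL}_r\times\mathrm{GL}_{n-r}$ act on
$$A=\operatorname{Hom}(K^r,K^n)\times\operatorname{Hom}(K^n,K^{n-r})$$
by $(g,g')(\alpha,\beta)=(\alpha g^{-1},g'\beta)$. Take $\theta=\det(g)^{-1}\det(g')$. The stable points are those with $\alpha$ injective and $\beta$ surjective, and $G$ acts freely on them. There the equation $\beta\alpha=0$ is transverse, and its zero locus has quotient $\mathrm{Gr}(r,n)$. The two standard representations give the tautological bundles $\mathcal S$ and $\mathcal Q$.

Every irreducible homogeneous bundle has the form $\mathbb S^\lambda\mathcal S^\vee\otimes\mathbb S^\mu\mathcal Q$, with $\mathbb S$ denoting Schur functors. Suppose it has a nonzero section. By the Borel–Weil theorem and the isomorphism $\det\mathcal S^\vee\cong\det\mathcal Q$, we may take $\lambda$ and $\mu$ to be partitions, and the space of sections is irreducible under $\mathrm{GL}_n$. The nonzero equivariant map
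$$\mathbb S^\lambda(K^n)^\vee\otimes\mathbb S^\mu K^n\to H^0(\mathbb S^\lambda\mathcal S^\vee\otimes\mathbb S^\mu\mathcal Q)$$
is therefore surjective. So every section is given by an equivariant polynomial in $(\alpha,\beta)$. Taking external tensor products and direct sums proves (1).

(2) The variety of flags $S_1\subset\dots\subset S_t$ is the transverse zero locus of a section of $\bigoplus_i\mathcal S_i^\vee\otimes\mathcal Q_{i+1}$ on a product of Grassmannians. For isotropic flags in a symplectic space, add the summand $\Lambda^2\mathcal S_t^\vee$.

In both cases, a line bundle with a nonzero section has the form $\bigotimes_i(\det\mathcal S_i^\vee)^{a_i}$ with $a_i\ge0$. Its space of sections is irreducible by Borel–Weil, so every section extends to the product of Grassmannians. Thus (2) is a case of (1). ∎

*Proof of Theorem B.* Extend $K$ so that the covering group $\Gamma$ is constant. Let $D'\subset X'$ be the reduced ramification divisor. It is smooth and fixed pointwise by $\Gamma$. Its complement $U'$ is finite over the complement of an ample divisor in $X$. So $U'$ is smooth and affine, hence a GIT complete intersection.

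Put
$$\varepsilon=1-\frac1{|\Gamma|}\sum_{\gamma\in\Gamma}\gamma .$$
Since $\varepsilon h(D')=0$, the Gysin triangle gives $\varepsilon h(U')\cong\varepsilon h(X')$, compatibly with the intersection forms.

The form $\delta_{X'}$ is perfect and $\Gamma$-invariant, so $\varepsilon$ is self-adjoint and the form remains perfect on $\varepsilon h(X')$. By Corollary 2.4(1),
$$\varepsilon H^i(X')\cong H^i(X')/H^i(X)$$
is monodromy-pure of weight $i$. ∎

## 7. Nearby cycles: proof of Theorem C

In the last two sections $\ell\ne p$, and we use $\bar{\mathbb Q}_\ell$-coefficients. Cohomology of $k$-schemes is taken over $\bar k$.

Fix a nontrivial additive character $\psi$ of $\mathbb F_p$. For a function $f$ on a $k$-scheme, let $\mathcal L_f$ be the corresponding Artin–Schreier sheaf. We first show that a general twist of this kind detects the weight of a perverse sheaf.

**Lemma 7.1.** *Let $Z\subset\mathbb A^n_k$ be closed, and let $\mathcal P$ be the affine space of polynomials of degree at most $3$ on $\mathbb A^n$. Let $S\neq0$ be a perverse sheaf on $Z$, pure of weight $w$. For all $f$ in a dense open subset of $\mathcal P$:*

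1. *the map $H^i_c(Z,S\otimes\mathcal L_f)\to H^i(Z,S\otimes\mathcal L_f)$ is an isomorphism for every $i$;*
2. *these groups vanish for $i\ne0$;*
3. *the group in degree $0$ is nonzero and pure of weight $w$.*

*Proof.* Evaluation embeds $Z$ as a closed subscheme of the dual space $\mathcal P^\vee$. The two Fourier transforms of $S$, defined with and without proper supports, agree and are perverse [La, §1.3].

Up to the shift by $\dim\mathcal P$, their stalks at a general $f$ are $R\Gamma_c(Z,S\otimes\mathcal L_f)$ and $R\Gamma(Z,S\otimes\mathcal L_f)$, by proper and generic base change. A perverse sheaf on $\mathcal P$ is generically a shifted local system. This proves (1) and (2). Purity follows from (1) and Deligne's upper and lower weight bounds [De].

It remains to show that the generic rank is nonzero. Fix an isomorphism $\bar{\mathbb Q}_\ell\cong\mathbb C$. For a finite extension $k'/k$, let $t$ be the trace function of $S$ on $Z(k')$. Put
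$$\hat t(f)=\sum_{z\in Z(k')}t(z)\,\psi(\operatorname{Tr}_{k'/\mathbb F_p}f(z)),\qquad v=\sum_z|t(z)|^2 .$$
On some nonempty open subset of its support, $S$ is a shift of a nonzero local system. The traces of powers of an invertible matrix cannot all vanish from some point on. So $v>0$ for arbitrarily large $k'$.

By interpolation, the values of a uniformly random $f\in\mathcal P(k')$ at any four or fewer distinct points are independent and uniform. Therefore
$$\mathbb E|\hat t|^2=v,\qquad\mathbb E|\hat t|^4\le3v^2 .$$
For the inequality, a term of the expanded fourth moment vanishes if one of its four points differs from the other three. In every remaining term, the points agree in pairs for one of the three pairings.

By Cauchy–Schwarz, if $v>0$ then $\hat t(f)\ne0$ for at least one third of all $f\in\mathcal P(k')$. If the generic rank were zero, the trace formula would confine these $f$ to a fixed proper closed subset of $\mathcal P$. This is impossible for large $k'$. ∎

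*Proof of Theorem C.* The assertion is local, so assume $\mathcal X$ is affine. In the formal case, Elkik's theorem [El, Théorème 7] identifies $\mathcal X$ with the completion of a flat affine scheme of finite type with smooth generic fibre. The nearby cycles agree [Be]. So we may assume $\mathcal X$ is a scheme.

Let $Z\subset\mathbb A^n_k$ be its special fibre, and put $\mathcal F=R\Psi_{\mathcal X}\bar{\mathbb Q}_\ell[d]$. This is a perverse sheaf with a nilpotent monodromy operator. After a choice of Frobenius lift, it is a mixed perverse sheaf on $Z$ [HZ, §§1.1–1.2]. Its simple constituents are therefore pure [BBD, 5.3.4].

*Reduction to one Galois representation.* Choose $f$ satisfying Lemma 7.1 for all these constituents. After an unramified extension of $K$, we may assume $f$ is defined over $k$. Put
$$\Phi(-)=H^0_c(Z,-\otimes\mathcal L_f).$$
By induction on length, properties (1) and (2) of Lemma 7.1 hold for all subquotients of $\mathcal F$. Thus $\Phi$ is exact on them. Consequently $\Phi(M_\bullet\mathcal F)$ is the monodromy filtration of $\Phi(\mathcal F)$, and
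$$\mathrm{gr}^M_j\Phi(\mathcal F)=\Phi(\mathrm{gr}^M_j\mathcal F).$$
By Lemma 7.1(3), a constituent of $\mathrm{gr}^M_j\mathcal F$ of weight $w$ gives a nonzero subquotient of this space of weight $w$. So it suffices to prove that $\Phi(\mathcal F)$ is monodromy-pure of weight $d$.

*Purity of this representation.* Lift $f$ to $\tilde f\in\mathcal O(\mathcal X)$ and put
$$\mathcal X'=\operatorname{Spec}\ \mathcal O(\mathcal X)\bigl[y,(py^{p-1}-1)^{-1}\bigr]\big/(y^p-y-\tilde f).$$
This is étale over $\mathcal X$. Its special fibre $Z'$ is the Artin–Schreier cover defined by $f$. Its generic fibre $U'$ is smooth and affine of dimension $d$.

Nearby cycles commute with étale pullback. Decomposing under the covering group of $Z'\to Z$, we see that the isomorphism
$$\Phi(\mathcal F)\xrightarrow{\sim}H^0(Z,\mathcal F\otimes\mathcal L_f)$$
is a direct summand of the natural map $H^d_c(Z',R\Psi)\to H^d(Z',R\Psi)$. The latter map has a Galois-equivariant factorization
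$$H^d_c(Z',R\Psi)\to H^d_c(U')\to H^d(U')\to H^d(Z',R\Psi).\tag{7.1}$$

To see this, choose a compactification $j$ of $\mathcal X'$ over $\mathcal O_K$. Adjunction gives morphisms
$$j_!R\Psi\bar{\mathbb Q}_\ell\to R\Psi j_!\bar{\mathbb Q}_\ell\to R\Psi Rj_*\bar{\mathbb Q}_\ell\to Rj_*R\Psi\bar{\mathbb Q}_\ell .$$
They restrict to the identity on $Z'$, so their composite is the canonical morphism. Taking cohomology and using proper base change gives (7.1).

By Corollary 2.4(2), the middle arrow of (7.1) factors through a monodromy-pure representation of weight $d$. Hence $\Phi(\mathcal F)$ is a direct summand of that representation. ∎

## 8. Affine varieties and ample divisors

**Proposition 8.1.** *Let $U$ be any smooth affine variety of dimension $d$ over $K$. For every $r\geq1$, the kernel of $N^r$ on $H^d_c(U)$ has weights at most $d+r-1$.*

*Proof.* Embed $U$ as a closed subvariety of $\mathbb A^n$. By Lemma 2.1, $H^d(U)$ is a direct summand of $H^d(\Omega)$, where $\Omega$ is the intersection of $U^{\rm an}$ with a sufficiently large polydisc. Rescale the coordinates so that this is the unit polydisc.

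Let $\mathcal X$ be the closure of $U$ in $\mathbb A^n_{\mathcal O_K}$, with special fibre $Z$, and put $\mathcal F=R\Psi_{\mathcal X}\bar{\mathbb Q}_\ell[d]$. The comparison of algebraic and formal nearby cycles [Be] gives $H^d(\Omega)=H^0(Z,\mathcal F)$.

Since $Z$ is affine, Artin vanishing makes $H^0(Z,-)$ right exact on perverse sheaves [BBD, 4.1.1]. Therefore
$$H^d(\Omega)/\operatorname{im}N^r=H^0(Z,\mathcal F/\operatorname{im}N^r).$$
The image of $N^r$ in $\mathcal F$ contains $M_{-r}\mathcal F$. By Theorem C, the quotient $\mathcal F/\operatorname{im}N^r$ thus has weights at least $d-r+1$. Its $H^0$ has the same lower bound [BBD, 5.1.14].

It follows that $H^d(U)/\operatorname{im}N^r$ has weights at least $d-r+1$. Poincaré duality, $H^d_c(U)\cong H^d(U)^\vee(-d)$, gives the assertion. ∎

*Proof of Theorem D.* A Frobenius lift grades $H^n_{\rm van}(Y)$ by weights, and $N$ lowers weights by $2$. Decompose this graded space into Jordan blocks for $N$. A block of length $r$ has weights
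$$c-r+1,\ c-r+3,\ \dots,\ c+r-1$$
for some integer $c$, which we call its centre. Its basis vector of monodromy degree $j$ has weight $c+j$. It therefore suffices to prove $|c-n|\le1$ for every block.

The variety $U=X\setminus Y$ is smooth and affine of dimension $n+1$. The exact sequence
$$H^n(X)\to H^n(Y)\to H^{n+1}_c(U)$$
embeds $H^n_{\rm van}(Y)$ in $H^{n+1}_c(U)$. A block of length $r$ lies in $\ker N^r$, so Proposition 8.1 gives $c+r-1\le(n+1)+r-1$. Thus $c\le n+1$.

By the hard Lefschetz theorem, the cup product on $H^n(Y)$ is nondegenerate on the image of $H^n(X)$. Hence $H^n_{\rm van}(Y)$ is identified with the orthogonal complement of that image, and
$$H^n_{\rm van}(Y)\cong H^n_{\rm van}(Y)^\vee(-n).$$
The set of centres is therefore invariant under $c\mapsto2n-c$. This gives $c\ge n-1$. ∎
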